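\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newcommand{\car}{\curvearrowright}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\pr}{\operatorname{pr}}
\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{mcor}[main]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}

\begin{document}

\title[Rigidity for product actions]{Rigidity for product actions of Kazhdan groups and of negatively curved groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma_1,\dots,\Gamma_n$ be infinite groups, each of which has property (T), or is acylindrically hyperbolic, or is non-amenable and biexact. We prove that if a free ergodic action of a finitely generated icc group $\Lambda$ is stably orbit equivalent to a product of free ergodic actions of the $\Gamma_i$, then it is induced from a product action with stably orbit equivalent factors. This was known for groups which are both biexact and Kazhdan. If all factors but one have property (T), the remaining one can be arbitrary. We show by examples that finite generation of $\Lambda$ is needed already for $\mathbb F_2\times\mathbb F_2$, and that an arbitrary factor cannot be allowed next to a free group.
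\end{abstract}

\maketitle

\section{Introduction}

Orbit equivalence theory asks how much of a probability measure preserving (pmp) action can be read off from its partition into orbits. For free ergodic actions of infinite amenable groups the answer is nothing \cite{OW80}. In particular, one cannot tell whether the group is a direct product. For products of negatively curved groups, N. Monod and Y. Shalom \cite{MS02} and H. Sako \cite{Sa09} proved that an orbit equivalence between two products with the same number of factors matches the factors. It is harder to produce a product decomposition of a group which is not known to have one. Irreducible lattices, such as the simple groups of \cite{BM00}, show that this is impossible for general actions of $\mathbb F_2\times\mathbb F_2$. This paper deals with product actions.

\begin{definition}
Let $\Gamma\car (X,\mu)$ be an ergodic pmp action and $\Lambda\car (Y,\nu)$ a free ergodic pmp action of countable groups.
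\begin{itemize}
\item $\Lambda\car Y$ is {\it stably orbit equivalent} (SOE) to $\Gamma\car X$ {\it with index $t$} if the restrictions of the two orbit equivalence relations to some non-null sets $X_0\subset X$ and $Y_0\subset Y$ are isomorphic, and $t=\mu(X_0)/\nu(Y_0)$.
\item $\Lambda\car Y$ is {\it induced} from $\Lambda_0\car Y_0$ if $Y_0\subset Y$ is invariant under the subgroup $\Lambda_0$ and the sets $\lambda Y_0$, $\lambda\in\Lambda/\Lambda_0$, partition $Y$. This forces $[\Lambda:\Lambda_0]<\infty$.
\item Suppose that $\Gamma\car X$ is the product of actions $\Gamma_i\car X_i$, $1\le i\le n$. An SOE with index $t$ {\it splits} if $\Lambda\car Y$ is induced from a product action
$$\Lambda_0=\Lambda_1\times\dots\times\Lambda_n\car Y_1\times\dots\times Y_n,$$
where $\Lambda_i\car Y_i$ is SOE to $\Gamma_i\car X_i$ with index $t_i$ and $t_1\cdots t_n=t/[\Lambda:\Lambda_0]$.
\end{itemize}
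\end{definition}

D. Drimbe \cite{Dr19} proved that, for free actions and icc $\Lambda$, every such SOE splits when the $\Gamma_i$ have property (T) and are biexact and weakly amenable. This is a counterpart of the product rigidity theorem for group factors of I. Chifan, R. de Santiago and T. Sinclair \cite{CdSS15}. C. Ding and Drimbe \cite{DD25} later removed weak amenability. We show that either one of the two remaining hypotheses suffices, provided that $\Lambda$ is finitely generated.

Following \cite{MS02}, let $\mathcal C_{\rm reg}$ be the class of countable groups $H$ with ${\rm H}^2_{\rm b}(H,\ell^2(H))\ne0$. These groups are non-amenable, and they include all countable acylindrically hyperbolic groups \cite{HO13,Os16}. Let $\mathcal N$ be the class of finite direct products of groups each of which is in $\mathcal C_{\rm reg}$ or is non-amenable and biexact.

\begin{main}\label{A}
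Let $\Gamma_i\car (X_i,\mu_i)$, $1\le i\le n$, be free ergodic pmp actions of countably infinite groups. Assume one of the following:
\begin{enumerate}
\item every $\Gamma_i$ has property (T) or belongs to $\mathcal N$;
\item $\Gamma_1,\dots,\Gamma_{n-1}$ have property (T), and $\Gamma_n$ is arbitrary.
\end{enumerate}
Let $\Lambda\car (Y,\nu)$ be a free ergodic pmp action of a finitely generated icc group.

Then every SOE between $\Lambda\car Y$ and $\Gamma_1\times\dots\times\Gamma_n\car X_1\times\dots\times X_n$ splits.
\end{main}

If all the $\Gamma_i$ have property (T), then so does $\Lambda$ by \cite[Corollary 1.4]{Fu99a}, and finite generation is automatic. Thus Theorem \ref{A} extends the results of \cite{Dr19,DD25} quoted above to all infinite property (T) groups, for instance to $SL_3(\mathbb Z)$.

It also applies to all non-elementary hyperbolic groups, with no spectral gap assumption on the actions. For these groups it is enough to assume that $L^\infty(Y)\rtimes\Lambda\cong (L^\infty(X)\rtimes\Gamma)^t$, where $\Gamma\car X$ is the product action, because this factor has a unique Cartan subalgebra up to unitary conjugacy \cite{PV12}. As an example, the groups of \cite{BM00} mentioned above are measure equivalent to $\mathbb F_2\times\mathbb F_2$, but never through a product action.

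In the property (T) case the proof does not use freeness of the actions $\Gamma_i\car X_i$. This yields a primeness criterion. Recall that an ergodic pmp equivalence relation is {\it prime} if it is not a direct product of two equivalence relations with infinite classes.

\begin{mcor}\label{B}
Let $\Lambda\car Y$ be a free ergodic pmp action of an infinite icc property (T) group. Its orbit equivalence relation is prime if and only if $\Lambda\car Y$ is not induced from a product of actions of two infinite groups.
\end{mcor}

Drimbe and C. Houdayer \cite{DH24} obtained such a criterion when $\Lambda$ is a product of Zariski dense discrete property (T) subgroups of simple algebraic groups.

Our last result shows that the statement of \cite{Dr19} becomes false if property (T) is merely deleted. It also shows that in Theorem \ref{A}(2) property (T) cannot be replaced by hyperbolicity.

\begin{main}\label{C}
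In each of the following cases, some product of free ergodic pmp actions of $\Gamma_1$ and $\Gamma_2$ has the same orbits as a free action of an icc group $\Lambda$, no finite index subgroup of which is a direct product of two non-trivial groups.
\begin{enumerate}
\item $\Gamma_1$ is any countably infinite residually finite group and $\Gamma_2=\mathbb F_2$.
\item $\Gamma_1=\mathbb F_2$ and $\Gamma_2=\mathbb Z$. In this case $\Lambda$ is finitely generated.
\end{enumerate}
\end{main}

A related failure of product rigidity, for twisted group factors of $\mathbb F_\infty\times\mathbb F_\infty$, was found in \cite{CN26}. We do not know whether all assumptions on the $\Gamma_i$ can be dropped from Theorem \ref{A} when $\Lambda$ is not inner amenable.

{\bf Comments on the proof of Theorem \ref{A}.}
The proof uses no von Neumann algebras. Let $n=2$ and let $c$ be the $\Lambda$-valued cocycle of the SOE. By Theorem \ref{split}, it suffices to confine $c|_{\Gamma_1}$ and $c|_{\Gamma_2}$, on a non-null set, to finitely many cosets of two commuting subgroups.

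If $\Gamma_1$ has property (T), local rigidity of cocycles \cite{Po05,Fu07} makes $c|_{\Gamma_1}$ independent of the second coordinate. The values of $c|_{\Gamma_2}$ then become equivariant maps $X_1\to\Lambda$. We show that $c|_{\Gamma_1}$ reduces to a subgroup which virtually centralizes the values of all such maps at once (Lemma \ref{minimal}).

If $\Gamma_1,\Gamma_2\in\mathcal N$, we start from the self-coupling of $\Gamma_1\times\Gamma_2$, as in \cite{Fu99a,MS02}. By the methods of \cite{MS02,Sa09} it virtually preserves the factors. From this we construct a discrete embedding of a finite index subgroup of $\Lambda$ in a product $G_1\times G_2$ of locally compact groups. At this point $\Lambda$ could still be an irreducible lattice. The key step uses the product structure of the space $X_1\times X_2$ to produce many measures on $\Lambda\backslash(G_1\times G_2)$ which are almost periodic under $G_i$. Together with finite generation, this gives $G_i$ a relatively compact conjugation invariant neighborhood of the identity. The preimages in $\Lambda$ of these two neighborhoods commute.

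\section{Preliminaries}

\subsection{Terminology}
Measure spaces are standard and $\sigma$-finite, maps are measurable, and null sets are ignored. For a subgroup $H<\Lambda$, we write $vC(H)$ for the group of elements of $\Lambda$ whose orbit under conjugation by $H$ is finite. It is normalized by $H$ and does not change if $H$ is replaced by a finite index subgroup. The group $\Lambda$ is {\it icc} if $vC(\Lambda)=\{e\}$. A {\it transversal} of an action is a measurable set meeting each orbit exactly once. Cocycles are always assumed to be trivial on stabilizers.

\subsection{Couplings}
By a {\it coupling} of countable groups $\Gamma$ and $\Lambda$ we mean a measure preserving action $\Gamma\times\Lambda\car(\Omega,m)$ such that $\Lambda$ acts freely and each of the two groups has a transversal of finite measure. The actions $\Gamma\car\Omega/\Lambda$ and $\Lambda\car\Omega/\Gamma$ then have stably isomorphic orbit equivalence relations.

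Conversely, let $\theta:X_0\to Y_0$ be an SOE with index $t$ between $\Gamma\car X$ and a free action $\Lambda\car Y$. As in \cite{Fu99b}, put
$$\Omega=\{(x,y)\in X\times Y\mid \theta(\Gamma x\cap X_0)=\Lambda y\cap Y_0\},$$
and let $m$ be the integral over $\mu$ of the counting measures on the fibers. This is an ergodic coupling with $\Omega/\Lambda=(X,\mu)$ and $\Omega/\Gamma=(Y,t\nu)$. The map $\Omega\to X$ is injective on $\Gamma$-orbits.

We identify $X$ and $Y$ with transversals in $\Omega$, and write $g\cdot x$ for the given action on $X$. The formula $g\cdot x=c(g,x)gx$ defines a cocycle $c:\Gamma\times X\to\Lambda$. Any cohomologous cocycle is obtained by changing the transversal $X$. A $\Lambda$-equivariant map $f$ on $\Omega$ is invariant under $g\in\Gamma$ if and only if $f(g\cdot x)=c(g,x)f(x)$ for $x\in X$.

\begin{lemma}\label{finite}
Let $\Omega$ be an ergodic coupling of $\Gamma$ and $\Lambda$.
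\begin{enumerate}
\item If $I$ is a countable $\Lambda$-set and $f:\Omega\to\Prob(I)$ is $\Gamma$-invariant and $\Lambda$-equivariant, then almost every $f(\omega)$ is supported on finite $\Lambda$-orbits.
\item If $H<\Lambda$ and $L^2(\Omega/H)$ has a non-zero $\Gamma$-invariant vector, then $[\Lambda:H]<\infty$.
\end{enumerate}
\end{lemma}

{\it Proof.} (1) The integral of $f$ over $\Omega/\Gamma$ is a finite $\Lambda$-invariant measure on $I$.

(2) If $\xi$ is such a vector, apply (1) to the normalization of $f(\omega)(\lambda H)=|\xi(\lambda^{-1}\omega)|^2$. \hfill$\blacksquare$

\begin{lemma}\label{commute}
Let $H\times H'$ act on a measure space, preserving the measure. Let $f,f'\ge0$ be integrable functions, invariant under $H$ and $H'$ respectively, with $ff'\neq0$. Then $H\times H'$ fixes a non-zero $L^2$-function.
\end{lemma}

{\it Proof.} The projections $P,P'$ onto the $H$- and $H'$-invariant vectors commute, and $\langle PP'\sqrt{f'},\sqrt f\rangle>0$. \hfill$\blacksquare$

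\subsection{Biexactness and bounded cohomology}
We will use the following three facts.
\begin{itemize}
\item[(F1)] If $H$ is biexact, there is a map $\alpha:H\to\Prob(H)$ such that $\|\alpha(shs')-s\alpha(h)\|_1\to0$ as $h\to\infty$, for all $s,s'\in H$ \cite[Definition 15.1.2]{BO08}.
\item[(F2)] For a separable unitary representation $\mathcal H$ of $H\times H'$ one has
$${\rm H}^2_{\rm b}(H\times H',\mathcal H)\cong {\rm H}^2_{\rm b}(H,\mathcal H^{H'})\oplus {\rm H}^2_{\rm b}(H',\mathcal H^{H}),$$
see \cite{BM02} and \cite[Section 3]{MS02}.
\item[(F3)] Given a coupling on which both groups act freely, induction of a separable unitary representation from one group to the other is injective on ${\rm H}^2_{\rm b}$ \cite[Theorem 4.4]{MS02}.
\end{itemize}

\begin{notation}
In Sections \ref{S:split}--\ref{S:kernel}, $\Gamma=\Gamma_1\times\Gamma_2\car X=X_1\times X_2$ is a product of two ergodic pmp actions, not necessarily free, and $\Lambda\car Y$ is a free ergodic pmp action of an icc group. We fix an SOE with index $t$ between them, with coupling $\Omega$ and cocycle $c$.
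\end{notation}

\section{From commuting subgroups to product actions}\label{S:split}

The next result takes the place of \cite[Theorem 3.1]{Dr19}. The use of virtual centralizers at the start of its proof follows \cite{CdSS15,Dr19}.

\begin{theorem}\label{split}
Assume that there are commuting subgroups $N_1,N_2<\Lambda$, a finite set $E\subset\Lambda$ and a non-null set $U\subset X$ such that, for $i=1,2$,
\begin{equation}\label{hyp}
c(g,x)\in EN_i\quad\text{whenever } g\in\Gamma_i\text{ and } x,\,g\cdot x\in U.
\end{equation}
Then the SOE splits.
\end{theorem}

{\it Proof.} If $\omega$ and $\lambda\omega$ both lie in $\Gamma_iU\subset\Omega$, then $\lambda^{-1}\in EN_i$ by \eqref{hyp}. So the image of $\Gamma_iU$ in $\Omega/N_i$ has at most $|E|$ points over each point of $X$. Hence the images of $\Gamma_1U$ and $\Gamma_2U$ in $\Omega/N_1N_2$ have finite measure. They overlap, so $[\Lambda:N_1N_2]<\infty$ by Lemmas \ref{commute} and \ref{finite}(2).

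Put $\Lambda_1=vC(N_2)\supset N_1$ and $\Lambda_2=vC(N_1)\supset N_2$. Since $\Lambda$ is icc, $\Lambda_1\cap\Lambda_2=\{e\}$. Thus $\Lambda_i\cap N_1N_2=N_i$, and $[\Lambda_i:N_i]<\infty$. It follows that $\Lambda_1=vC(\Lambda_2)$ and $\Lambda_2=vC(\Lambda_1)$. These groups normalize each other and meet trivially, so they commute.

Let $\Lambda_0=\Lambda_1\times\Lambda_2$. The group $\Gamma\times\Lambda_0$ has finitely many ergodic components in $\Omega$. After shrinking $U$, we may assume that one of them, $\Omega_0$, contains $U$.

{\bf Claim 1.} There is a $\Gamma_1\times\Lambda_1$-invariant, $\Lambda_2$-equivariant map $q_2:\Omega_0\to\Lambda_2$.

{\it Proof of Claim 1.} The set $F(\omega)=\{\lambda\in\Lambda_2\mid\lambda^{-1}\omega\in\Lambda_1\Gamma_1U\}$ has at most $|E|$ elements. The map $F$ is $\Gamma_1\times\Lambda_1$-invariant and $\Lambda_2$-equivariant. Enumerate $\Gamma_2=\{h_1,h_2,\dots\}$. By ergodicity, some $F(h_k\omega)$ is non-empty. So the common stabilizer $S(\omega)<\Lambda_2$ of all the sets $F(h_k\omega)$ is finite.

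The map $S$ is $\Gamma$-invariant and equivariant for conjugation by $\Lambda_0$. Lemma \ref{finite}(1), applied to the uniform measure on $S(\omega)$, gives $S(\omega)\subset vC(\Lambda_0)=\{e\}$. Send $\omega$ to the shortest tuple $(F(h_1\omega),\dots,F(h_k\omega))$ with trivial stabilizer. These tuples lie in a countable free $\Lambda_2$-set, which maps equivariantly to $\Lambda_2$. \hfill$\square$

Define $q_1:\Omega_0\to\Lambda_1$ symmetrically. Then $X'=\{q_1=q_2=e\}$ is a transversal for $\Lambda_0\car\Omega_0$. It carries an ergodic action of $\Gamma$, and the associated cocycle $c'$ satisfies $c'(\Gamma_i\times X')\subset\Lambda_i$. By the cocycle identity, $c'(g,\cdot)$ is $\Gamma_2$-invariant for $g\in\Gamma_1$, and $\Gamma_1$-invariant for $g\in\Gamma_2$.

Normalize the measure on $X'$. Let $p_1:X'\to X_1'$ and $p_2:X'\to X'_2$ be the factors given by the $\Gamma_2$-invariant and the $\Gamma_1$-invariant sets, respectively. They are independent, since the two conditional expectations commute and $\Gamma$ is ergodic. There are cocycles $c_i:\Gamma_i\times X_i'\to\Lambda_i$ with
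$$c'((g_1,g_2),x)=c_1(g_1,p_1(x))\,c_2(g_2,p_2(x)).$$
The natural map $\pi:X'\to\Omega/\Lambda=X_1\times X_2$ is a finite-to-one factor map. It has the form $(\pi_1\circ p_1,\pi_2\circ p_2)$, for factor maps $\pi_i:X_i'\to X_i$. Let $\Gamma_i\times\Lambda_i$ act on $\Omega_i=\Lambda_i\times X_i'$ by $(g,\lambda)(\lambda',x)=(\lambda\lambda'c_i(g,x)^{-1},g\cdot x)$.

{\bf Claim 2.} $\Omega_i$ is an ergodic coupling of $\Gamma_i$ and $\Lambda_i$.

{\it Proof of Claim 2.} We only need a $\Gamma_i$-transversal of finite measure. The map $(p_1,p_2)$ extends to a $\Gamma\times\Lambda_0$-equivariant map $P:\Omega_0\to\Omega_1\times\Omega_2$, which preserves the measure up to a constant. It is bijective on $\Gamma$-orbits, because $\Omega_0\to X$ factors through it.

Choose integrable functions $f_i>0$ on $\Omega_i$. As $\Gamma$ has a transversal in $\Omega_0$, the function $(f_1\otimes f_2)\circ P$ is summable on almost every $\Gamma$-orbit. So $f_i$ is summable on almost every $\Gamma_i$-orbit. Selecting in each orbit one of the finitely many points where $f_i$ is largest, we get a transversal $Y_i$. Then $P^{-1}(Y_1\times Y_2)$ is a $\Gamma$-transversal in $\Omega_0$, so $Y_1$ and $Y_2$ have finite measure. \hfill$\square$

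{\bf Claim 3.} The maps $(p_1,p_2)$, $\pi_1$ and $\pi_2$ are isomorphisms.

{\it Proof of Claim 3.} For $x\in X'$, the set
$$T(x)=\{\lambda\in\Lambda\mid\lambda x\in X',\ p_1(\lambda x)=p_1(x)\}$$
is finite and contains $e$. For $g\in\Gamma_1$ we have
$$T(g\cdot x)=c_1(g,p_1(x))\,T(x)\,c_1(g,p_1(x))^{-1}.$$
Average the uniform measure on $T(x)$ over the fibers of $p_1$. This gives a $\Gamma_1$-invariant map $\Omega_1\to\Prob(\Lambda)$ which is equivariant for conjugation by $\Lambda_1$. By Claim 2 and Lemma \ref{finite}(1), $T(x)\subset vC(\Lambda_1)=\Lambda_2$. Since $X'$ is a $\Lambda_0$-transversal, $T(x)=\{e\}$.

This says that $({\rm id}\times\pi_2)\circ(p_1,p_2):X'\to X_1'\times X_2$ is injective. Hence both factor maps $(p_1,p_2)$ and $\pi_2$ are isomorphisms. By symmetry, so is $\pi_1$. \hfill$\square$

By Claim 3, $X'$ is a transversal for $\Lambda\car\Omega$. Therefore $m(X')=1$, the sets $\lambda\Omega_0$, $\lambda\in\Lambda/\Lambda_0$, partition $\Omega$, and $P$ is a measure preserving isomorphism. Dividing by $\Gamma$, we see that $\Lambda\car Y$ is induced from $\Lambda_1\times\Lambda_2\car Y_1\times Y_2$. In particular, $\Lambda_i\car Y_i$ is free and ergodic. The coupling $\Omega_i$ shows that it is SOE to $\Gamma_i\car X_i$, with index $t_i$ equal to the measure of $Y_i$. Finally, $t_1t_2=m(\Omega_0/\Gamma)=t/[\Lambda:\Lambda_0]$. \hfill$\blacksquare$

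\section{Splitting off a property (T) factor}

Let $H\car X$ be an ergodic pmp action and $u:H\times X\to\mathcal U(\mathcal H)$ a cocycle, with $\mathcal H$ separable. A sequence of maps $\xi_k$ from $X$ to the unit sphere of $\mathcal H$ is {\it almost equivariant} if $\|\xi_k(g\cdot x)-u(g,x)\xi_k(x)\|\to0$ in measure, for all $g\in H$. We call the action {\it Kazhdan} if, for all such $u$ and $(\xi_k)$, there are equivariant maps $\zeta_k$ into the unit sphere with $\|\xi_k-\zeta_k\|\to0$ in measure. This is a form of property (T) for the orbit equivalence relation.

\begin{lemma}\label{kazhdan}
If $\Gamma_1$ or $\Lambda$ has property (T), then $\Gamma_1\car X_1$ is Kazhdan.
\end{lemma}

{\it Proof.} For a property (T) group, almost invariant vectors are close to invariant ones. Also, equivariant maps have constant norm by ergodicity. So if $\Gamma_1$ has property (T), it suffices to use its representation on $L^2(X_1,\mathcal H)$.

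Suppose that $\Lambda$ has property (T), and let $r:\Omega\to X_1$ be the projection. The group $\Lambda$ acts by translation on the Hilbert space of maps $\xi:\Omega\to\mathcal H$ which satisfy $\xi((g_1,g_2)\omega)=u(g_1,r(\omega))\xi(\omega)$ and are square integrable on $Y$. Let $\tilde\xi_k$ be the element of this space equal to $\xi_k\circ r$ on $Y$. Then $\tilde\xi_k-\xi_k\circ r\to0$ in measure on every set of finite measure. Hence the $\tilde\xi_k$ are almost $\Lambda$-invariant. The $\Lambda$-invariant vectors are also $\Gamma_2$-invariant, so they have the form $\zeta\circ r$ with $\zeta$ equivariant. \hfill$\blacksquare$

In the next lemma, property (T) is applied to vectors built from finer and finer partitions. This idea comes from A. Ioana's work on profinite actions \cite{Io08}.

\begin{lemma}\label{minimal}
Let $H\car(X,\mu)$ be a Kazhdan action and $c_0:H\times X\to\Lambda$ a cocycle into a countable group. Then there are a subgroup $A<\Lambda$ and a non-null set $U\subset X$ such that:
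\begin{enumerate}
\item $c_0(g,x)\in A$ whenever $x,\,g\cdot x\in U$;
\item if $I$ is a countable $\Lambda$-set and $\phi:X\to I$ is equivariant, i.e.\ $\phi(g\cdot x)=c_0(g,x)\phi(x)$, then the orbit $A\phi(x)$ is finite for almost every $x\in U$.
\end{enumerate}
\end{lemma}

{\it Proof.} Extend every equivariant map $\phi$ to $\Lambda\times X$ by $\phi(\lambda,x)=\lambda\phi(x)$. Consider the $\sigma$-algebra on $\Lambda\times X$ generated by all equivariant maps into countable $\Lambda$-sets. By separability it is generated, modulo null sets, by a sequence of them, with targets $I_1,I_2,\dots$. Let $p:X\to Z=\prod_jI_j$ be their product.

Put $\tau=\sum_\lambda a_\lambda\,\lambda p_*\mu$, where $a_\lambda>0$ and $\sum a_\lambda=1$. The action $\Lambda\car(Z,\tau)$ is non-singular and ergodic. Every equivariant map from $X$ to a countable $\Lambda$-set is the composition of $p$ with a $\Lambda$-equivariant map on $Z$.

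The same holds for an equivariant map $f:X\to\Prob(Z)$. Indeed, let $\mathcal P_k$ be the partition of $Z$ according to the first $k$ coordinates. Then $f$ is determined by the maps $x\mapsto\{C\in\mathcal P_k\mid f(x)(C)>q\}$, for $k\geq 1$ and rational $q>0$. These are equivariant maps into the countable $\Lambda$-sets of finite subsets of $\mathcal P_k$.

For probability measures, write $d(\alpha,\beta)=\sup_C|\alpha(C)-\beta(C)|$.

{\bf Claim.} There is a $\Lambda$-equivariant map $\eta:Z\to\Prob(Z)$ such that, for almost every $z$, we have $\eta(z)\ll\tau$ and
\begin{equation}\label{ball}
\eta(z)(B(z))>\tfrac9{10},\quad\text{where } B(z)=\{z'\mid d(\eta(z),\eta(z'))<\tfrac1{10}\}.
\end{equation}

{\it Proof of the Claim.} Let $\pi$ be the Koopman representation of $\Lambda$ on $L^2(Z,\tau)$. Let $\xi_k(z)\in L^2(Z,\tau)$ be the normalized indicator function of the atom of $\mathcal P_k$ containing $z$. Fix $\lambda\in\Lambda$ and put $r=d(\lambda\tau)/d\tau$. Since $\lambda$ permutes $\mathcal P_k$, the martingale convergence theorem gives
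\begin{equation}\label{mart}
\langle\pi(\lambda)\xi_k(z),\xi_k(\lambda z)\rangle=\frac{\mathbb E(\sqrt r\,|\mathcal P_k)}{\sqrt{\mathbb E(r|\mathcal P_k)}}(\lambda z)\longrightarrow1
\end{equation}
for almost every $z$. So $(\xi_k\circ p)$ is almost equivariant for the cocycle $\pi\circ c_0$. Let $\zeta_k$ be equivariant maps as in the definition of a Kazhdan action. By the previous discussion, $|\zeta_k(x)|^2\tau=\eta_k(p(x))$ for a $\Lambda$-equivariant map $\eta_k:Z\to\Prob(Z)$.

The functions $\delta_k(z)=d(\eta_k(z),\xi_k(z)^2\tau)$ tend to $0$ in $p_*\mu$-measure. By \eqref{mart} they do so for every translate of $p_*\mu$, and hence for $\tau$. Choose $k$ such that $D=\{\delta_k<\frac1{20}\}$ has $\tau(D)>\frac{19}{20}$. Then choose $C\in\mathcal P_k$ with $\tau(C\cap D)>\frac{19}{20}\tau(C)$, and put $\eta=\eta_k$. For $z\in C\cap D$ we have $B(z)\supset C\cap D$, which gives \eqref{ball}. By ergodicity, \eqref{ball} holds almost everywhere. \hfill$\square$

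Restrict to a conull invariant set on which the Claim holds everywhere. If $d(\eta(z),\eta(z'))<\frac12$, then $\eta(z)(B(z'))>\frac4{10}$. So $B(z)$ meets $B(z')$, and $d(\eta(z),\eta(z'))<\frac15$. Therefore the condition $d(\eta(z),\eta(z'))<\frac15$ defines a $\Lambda$-invariant equivalence relation. Its classes are non-null by \eqref{ball}, so there are countably many.

Choose a class $F$ such that $U=p^{-1}(F)$ is non-null, and let $A$ be the stabilizer of $F$. Then (1) holds, and $A$ acts ergodically on $F$.

Let $\phi=\bar\phi\circ p$ be as in (2). Then $\bar\phi$ maps almost all of $F$ into one $A$-orbit $J$. For almost every $z\in F$, the measure $\theta=\bar\phi_*\eta(z)$ satisfies $\theta(J)>\frac9{10}$ and $d(a\theta,\theta)<\frac15$ for all $a\in A$. Take a finite set $J_0\subset J$ with $\theta(J_0)>\frac9{10}$. If $J$ were infinite, B. H. Neumann's lemma would give $a\in A$ with $aJ_0\cap J_0=\emptyset$. This is a contradiction. \hfill$\blacksquare$

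\begin{theorem}\label{T}
If $\Gamma_1\car X_1$ is Kazhdan and $\Lambda$ is finitely generated, then the SOE splits.
\end{theorem}

{\it Proof.} The cocycles $\Gamma_1\times X_1\to\Lambda$ form a Polish space under convergence in measure. We recall why cohomology classes are open in it (cf.\ \cite{Po05} and \cite[Theorem 4.2]{Fu07}). Suppose $c_k\to c_0$. Let $u(g,x)$ act on the $k$-th summand of $\bigoplus_k\ell^2(\Lambda)$ by $\delta_\lambda\mapsto\delta_{c_k(g,x)\lambda c_0(g,x)^{-1}}$, and let $\xi_k$ be the vector $\delta_e$ of that summand. For large $k$, a nearby equivariant map $\zeta_k$ has a coordinate of modulus $>\frac34$ in the $k$-th summand on a non-null set, hence almost everywhere. The position of this unique coordinate is a map $X_1\to\Lambda$ which makes $c_k$ and $c_0$ cohomologous.

So there are only countably many classes. Hence the cocycles $(g,x)\mapsto c(g,(x,s))$ of $\Gamma_1\car X_1$ are cohomologous to a single cocycle $c_0$, for all $s$ in a non-null set $B\subset X_2$. By measurable selection and a change of transversal, we may assume that they equal $c_0$.

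If $h\in\Gamma_2$ and $s,\,h\cdot s\in B$, the cocycle identity shows that $\phi(x)=c(h,(x,s))$ satisfies
$$\phi(g\cdot x)=c_0(g,x)\,\phi(x)\,c_0(g,x)^{-1},\qquad g\in\Gamma_1.$$
Let $A<\Lambda$ and $U_1\subset X_1$ be given by Lemma \ref{minimal}. Put $D=vC(A)$ and $U=U_1\times B$. Whenever $x,\,g\cdot x\in U$, we obtain
$$c(g,x)\in A\ \text{ if }g\in\Gamma_1,\qquad c(g,x)\in D\ \text{ if }g\in\Gamma_2.$$
Since $U$ is a rectangle, $c(g,x)$ lies in the group $AD$ for all $g\in\Gamma$ with $x,\,g\cdot x\in U$. So the image of $\Gamma U$ in $\Omega/AD$ has finite measure, and $[\Lambda:AD]<\infty$ by Lemma \ref{finite}(2).

In particular, $AD$ is finitely generated. Thus there is a finite set $S\subset D$, invariant under conjugation by $A$, with $AD=A\langle S\rangle$. Let $N_2=\langle S\rangle$, and let $N_1$ be the centralizer of $S$ in $A$. Then $[A:N_1]<\infty$ and $[\Lambda:N_1N_2]<\infty$. Moreover, $D\cap N_1\subset vC(N_1N_2)=\{e\}$. So $D\cap N_1N_2=N_2$, and $[D:N_2]<\infty$. Hence \eqref{hyp} holds, and Theorem \ref{split} applies. \hfill$\blacksquare$

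\section{From invariant kernels to commuting subgroups}\label{S:kernel}

Let $W,W'$ be measure spaces with measure preserving actions of $\Lambda$. A {\it kernel} from $W$ to $W'$ is a function $k:W\times W'\to[0,\infty)$ which is invariant under the diagonal action, and for which $w\mapsto\int k(w,w')\,dw'$ is essentially bounded. A {\it positive kernel on $W$} is a kernel from $W$ to $W$ which is non-zero almost everywhere.

\begin{theorem}\label{K}
Assume that $\Gamma\car X$ is free and $\Lambda$ is finitely generated. If there are positive kernels on $W_1=\Omega/\Gamma_2$ and on $W_2=\Omega/\Gamma_1$, then the SOE splits.
\end{theorem}

We first prove an infinite measure version of the classical construction of the Kronecker factor. Call $Q\subset\Lambda$ {\it tight on} $(W,m)$ if, for every $\varepsilon>0$ and every $F'\subset W$ of finite measure, there is $F''\subset W$ of finite measure such that $m(\lambda F'\setminus F'')\le\varepsilon$ for all $\lambda\in Q$.

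\begin{lemma}\label{completion}
Suppose that there is a positive kernel on $(W,m)$. Then there exist a separable Hilbert space $\mathcal H$, a closed locally compact subgroup $G<\mathcal U(\mathcal H)$ whose matrix coefficients vanish at infinity, a homomorphism $\rho:\Lambda\to G$ with dense image, and a $\Lambda$-equivariant map $v:W\to\mathcal H\setminus\{0\}$ such that:
\begin{enumerate}
\item $\int_W|\langle\xi,v(w)\rangle|^2\,dw<\infty$ for all $\xi\in\mathcal H$;
\item only the identity of $G$ fixes almost every $v(w)$;
\item the preimage under $\rho$ of any compact set is tight on $W$.
\end{enumerate}
\end{lemma}

{\it Proof.} Replacing $k(w,w')$ by $\min(k(w,w'),k(w',w),1)$, we may assume that $k$ is symmetric and bounded. By Schur's test, it defines a bounded self-adjoint operator $T$ on $L^2(W)$, which commutes with $\Lambda$. If $m(F)<\infty$, the restriction of $T$ to $L^2(F)$ is Hilbert--Schmidt.

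Let $\mathcal H=(\ker T)^\perp$, let $\rho$ be the representation of $\Lambda$ on $\mathcal H$, and let $G$ be the closure of $\rho(\Lambda)$ in $\mathcal U(\mathcal H)$ for the strong topology. Put $v(w)=k(w,\cdot)$. Since $\langle\xi,v(w)\rangle=(T\xi)(w)$, almost every $v(w)$ lies in $\mathcal H$, and (1) and (2) hold.

We show that $Q=\{\lambda\mid m(\lambda F\cap F)\ge\delta\}$ is tight whenever $m(F)<\infty$ and $\delta>0$. Given $F'$ and $\varepsilon$, choose $a>0$ such that $(F\times F')\cap\{k<a\}$ has measure at most $\varepsilon\delta/2$. The set $(F\times W)\cap\{k\ge a\}$ has finite measure. Choose $F''$ of finite measure such that the part of this set outside $F\times F''$ has measure at most $\varepsilon\delta/2$. By invariance of $k$,
$$m(\lambda F\cap F)\,m(\lambda F'\setminus F'')\le\varepsilon\delta\quad\text{for all }\lambda\in\Lambda.$$
So $Q$ is tight.

It follows that the vectors $\rho(\lambda)T1_{F'}=T1_{\lambda F'}$, $\lambda\in Q$, lie within $\|T\|\sqrt\varepsilon$ of a compact set, for every $\varepsilon>0$. Hence $\rho(Q)\xi$ is relatively compact for every $\xi\in\mathcal H$. As $Q=Q^{-1}$, the set $\rho(Q)$ is relatively compact in $G$.

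Now let $\xi,\eta\in\mathcal H$, and put $O=\{g\in G\mid|\langle g\xi,\eta\rangle|>1\}$. Approximating $\xi$ and $\eta$ by bounded functions with supports of finite measure, we see that $\rho^{-1}(O)$ is contained in a set $Q$ as above. Since $O$ is open, it is relatively compact. Such sets $O$ cover $G$, and all remaining assertions follow. \hfill$\blacksquare$

Note that $G$ acts properly on $\mathcal H\setminus\{0\}$, because its matrix coefficients vanish at infinity.

{\it Proof of Theorem \ref{K}.} Let $\mathcal H_i,G_i,\rho_i,v_i$ be given by Lemma \ref{completion} for $W_i$, and view $v_i$ as a map on $\Omega$. Put $G=G_1\times G_2$ and $\rho=(\rho_1,\rho_2)$. We proceed through four claims.

{\bf Claim 1.} The preimage $Q$ under $\rho$ of a compact set is finite.

{\it Proof of Claim 1.} The set $Q$ is tight on $W_1$ and on $W_2$. So there are finite sets $S_i\subset\Gamma_i$ such that $m(\lambda Y\cap(S_1\times S_2)Y)\ge t/2$ for all $\lambda\in Q$. But $L^2(\Omega)$ is a multiple of the regular representation of $\Lambda$, so its coefficients vanish at infinity. \hfill$\square$

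Let $\pr:G\to\rho(\Lambda)\backslash G$ be the quotient map. Consider the images under $\pr$ of the finite measures on $G$ that are absolutely continuous with respect to Haar measure. Let $\mathcal M$ be their closed span in the total variation norm. This is a separable Banach space, on which $G_2$ acts continuously and isometrically by right translations. Let $\mathcal M_0$ be the closed invariant subspace of vectors with relatively compact orbit. We construct elements of $\mathcal M_0$ from two families of measures.

First, fix a dense sequence $(\xi_j)$ in $\mathcal H_1$. Let $\beta(\omega)$ be the normalized left Haar measure on the first non-empty set of the form $\{g\in G_1\mid|\langle g\xi_j,v_1(\omega)\rangle|>1\}$. It is absolutely continuous and has compact support. The map $\beta:\Omega\to\Prob(G_1)$ is $\Gamma_2$-invariant and $\Lambda$-equivariant.

Second, put ${\bf v}(\omega)=(v_2(h\omega))_{h\in\Gamma_2}$, and let $K_\omega<G_2$ be the stabilizer of this tuple. It is compact and depends only on the $\Gamma$-orbit of $\omega$. For $s\in X_2$, let $\Omega^s=\Lambda(X_1\times\{s\})$, with the $\Lambda$-invariant measure extending $\mu_1$. These measures disintegrate $m$ over $X_2$, and $\Gamma_1\times\Lambda$ acts ergodically on $\Omega^s$.

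The $G_2$-orbits in $(\mathcal H_2\setminus\{0\})^{\Gamma_2}$ are closed, so the orbit space is countably separated. Thus, for almost every $s$, the map ${\bf v}$ sends almost all of $\Omega^s$ into one orbit. For $\omega,\omega'\in\Omega^s$, let $\kappa(\omega',\omega)$ be the right $K_\omega$-invariant probability measure on the coset $\{g\in G_2\mid g{\bf v}(\omega)={\bf v}(\omega')\}$. The map $\kappa$ is $\Gamma_1$-invariant in each variable, and
\begin{equation}\label{kappa}
\kappa(\lambda'h\omega',\lambda h\omega)=\rho_2(\lambda')\,\kappa(\omega',\omega)\,\rho_2(\lambda)^{-1},\qquad h\in\Gamma_2,\ \lambda,\lambda'\in\Lambda.
\end{equation}
For a measurable set $A\subset X_1$ and $\omega\in\Omega^s$, define
$$\Psi_A(\omega)=\pr_*\int_A\beta(x,s)\times\kappa((x,s),\omega)\,d\mu_1(x).$$

{\bf Claim 2.} For almost every $\omega$, we have $\Psi_A(\omega)\in\mathcal M_0$ for all $A$.

{\it Proof of Claim 2.} The measure $\theta=\int_{\Omega^s/\Gamma_1}\kappa(\omega',\omega)\,d\omega'$ on $G_2$ is left $\rho_2(\Lambda)$-invariant by \eqref{kappa}. If $C\subset G_2$ is compact, then $\theta(C)$ is at most the measure of
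$$\{\omega'\in\Omega^s/\Gamma_1\mid v_2(\omega')\in Cv_2(\omega)\}.$$
The compact set $Cv_2(\omega)$ is covered by finitely many sets $\{|\langle\xi,\cdot\rangle|>1\}$, with $\xi$ in a fixed countable dense subset of $\mathcal H_2$. By Lemma \ref{completion}(1) and Fubini's theorem, for almost every $s$ the preimages of all such sets have finite measure in $\Omega^s/\Gamma_1$. So $\theta$ is a Radon measure. As $\rho_2(\Lambda)$ is dense, $\theta$ is a Haar measure.

It follows that $\int_{X_1}\kappa((x,s),\omega)\,d\mu_1(x)$ is absolutely continuous. Every $\beta(x,s)$ is absolutely continuous too. By Fubini's theorem the integral defining $\Psi_A(\omega)$ is absolutely continuous on $G$, so $\Psi_A(\omega)\in\mathcal M$.

The map $\Psi_A$ is clearly $\Gamma_1$-invariant. Let $h\in\Gamma_2$. Then $h\omega\in\Omega^{h\cdot s}$, and $(x,h\cdot s)=\lambda h(x,s)$ with $\lambda=c(h,(x,s))$. By \eqref{kappa}, the integrand for $h\omega$ at $x$ is the left translate by $\rho(\lambda)$ of the integrand for $\omega$ at $x$. Thus $\Psi_A(h\omega)=\Psi_A(\omega)$. Also, $\Psi_A(\lambda\omega)=\Psi_A(\omega)\rho_2(\lambda)^{-1}$ for all $\lambda\in\Lambda$.

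So $\Psi_A$ defines a $\Lambda$-equivariant map $Y\to\mathcal M$. The image of $\nu$ is a probability measure invariant under $\rho_2(\Lambda)$, hence under $G_2$. Any point of its support has totally bounded orbit, because the $\varepsilon$-balls around the points of that orbit all have the same positive measure. This proves the claim for each fixed $A$. It holds for all $A$ at once, since $\|\Psi_A(\omega)-\Psi_{A'}(\omega)\|\le\mu_1(A\triangle A')$ and the measure algebra is separable. \hfill$\square$

The closure $L$ of the image of $G_2$ in the isometry group of $\mathcal M_0$, for pointwise convergence, is a compact group. Let $\pi:G_2\to L$ be the resulting continuous homomorphism.

{\bf Claim 3.} The kernel $N$ of $\pi$ is discrete.

{\it Proof of Claim 3.} Fix $\omega\in\Omega^s$ as in Claim 2, and write $K=K_\omega$. Choose a compact set $C\subset G_1$ which supports $\beta(x,s)$ for all $x$ in a non-null set $A_0$. The support of $\kappa((x,s),\omega)$ defines a map $A_0\to G_2/K$. Let $g_0K$ be a point in its essential range.

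For every compact neighborhood $O$ of $g_0$, there is then a non-null $A\subset A_0$ such that $\Psi_A(\omega)$ is concentrated on $\pr(C\times OK)$. Every $h\in N$ fixes this non-zero measure, so $\pr(C\times OKh)$ meets $\pr(C\times OK)$. This means that
$$N\subset KO^{-1}DOK,\quad\text{where } D=\{\rho_2(\lambda)\mid\rho_1(\lambda)\in CC^{-1}\}.$$
By Claim 1, $D$ meets every compact set in a finite set. Letting $O$ shrink, we get $N\subset Kg_0^{-1}Dg_0K$. The right side is a locally finite union of compact double cosets of $K$. Hence $N\cap K$ is open in $N$.

So $\omega\mapsto N\cap K_\omega$ takes values in the set of compact open subgroups of $N$. This set is countable, because $N$ is second countable. The map is $\Gamma$-invariant and $\Lambda$-equivariant, so by Lemma \ref{finite}(1) and ergodicity it has finitely many essential values. Their intersection is open in $N$, and it is trivial by Lemma \ref{completion}(2). \hfill$\square$

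{\bf Claim 4.} The identity of $G_2$ has a relatively compact open neighborhood $V_2$ which is invariant under conjugation by $\rho_2(\Lambda)$.

{\it Proof of Claim 4.} Let $S$ be a finite symmetric generating set of $\rho_2(\Lambda)$. Let $C$ be a compact neighborhood of $e$ with $C\cap N=\{e\}$. Choose an open neighborhood $C'\subset C$ of $e$ with $sC's^{-1}\subset C$ for all $s\in S$. The compact set $\pi(C\setminus C')$ does not contain $e$. Since $L$ is compact, this set misses some conjugation invariant open neighborhood $O$ of $e$ in $L$. Then $V_2=C\cap\pi^{-1}(O)=C'\cap\pi^{-1}(O)$ satisfies $sV_2s^{-1}\subset V_2$ for all $s\in S$. \hfill$\square$

By symmetry we obtain $V_1\subset G_1$ with the same properties. If $\rho_2(a)\in V_2$ and $\rho_1(b)\in V_1$, then
$$aba^{-1}b^{-1}\in\rho^{-1}(V_1V_1^{-1}\times V_2V_2^{-1}).$$
This set is conjugation invariant, and it is finite by Claim 1. As $\Lambda$ is icc, it equals $\{e\}$. So the groups $N_1=\langle\rho_2^{-1}(V_2)\rangle$ and $N_2=\langle\rho_1^{-1}(V_1)\rangle$ commute.

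Choose a non-null set $U\subset X$ which each $v_i$ maps into a compact subset of $\mathcal H_i\setminus\{0\}$. If $g\in\Gamma_1$ and $x,\,g\cdot x\in U$, then $v_2(g\cdot x)=\rho_2(c(g,x))v_2(x)$. By properness, $\rho_2(c(g,x))$ lies in a fixed compact set, which is covered by finitely many sets $\rho_2(\lambda)V_2$. This proves \eqref{hyp} for $i=1$, and the case $i=2$ is symmetric. Theorem \ref{split} finishes the proof. \hfill$\blacksquare$

\section{Proofs of Theorem \ref{A} and Corollary \ref{B}}

It remains to produce positive kernels. The two claims in the next proof are a version of the factor matching theorems of \cite{MS02,Sa09}, and we use the arguments of those papers. We give the details because we allow torsion and factors of both kinds. For $J\subset\{1,\dots,r\}$ we write $H_J=\prod_{j\in J}H_j$, and $\hat i$ denotes the complement of $\{i\}$.

\begin{lemma}\label{kernels}
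Let $\Gamma=H_1\times\dots\times H_r$, $r\ge2$, where each $H_j$ is in $\mathcal C_{\rm reg}$ or is non-amenable and biexact. Let $\Omega$ be the coupling of an SOE between free ergodic pmp actions $\Gamma\car X$ and $\Lambda\car Y$.

Then $\Lambda\car Y$ is induced from an action $\Lambda'\car Y'$ with the following property. If $\Omega'\subset\Omega$ is the preimage of $Y'$, then for every $J$ there is a positive kernel on the $\Lambda'$-space $\Omega'/H_J$.
\end{lemma}

{\it Proof.} Put $W_j=\Omega/H_{\hat j}$. The space $Z=(\Omega\times Y)/\Lambda$ has finite measure, and $\Gamma$ acts on it through the first coordinate. The $\Gamma$-invariant subsets of $Z$ correspond to the $\Lambda$-invariant subsets of $Y\times Y$.

The space $(\Omega\times\Omega)/\Lambda$ is a coupling of $\Gamma$ with itself. We identify it with $Z\times\Gamma$, in such a way that the second copy of $\Gamma$ acts by right translations. The first copy then acts by $g(z,\gamma)=(gz,b(g,z)\gamma)$, for a cocycle $b=(b_1,\dots,b_r)$. We have $(\Omega\times W_j)/\Lambda=Z\times H_j$.

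A kernel from $W_i$ to $W_j$ is a non-negative integrable $H_{\hat i}$-invariant function on $Z\times H_j$. Conversely, any such function $k$ becomes a kernel after division by $1+\int k(w,w')\,dw'$. By taking a convergent sum, we find a kernel $k_{ij}$ whose support is essentially the largest possible. This support is invariant under both copies of $\Gamma$. So it equals $E_{ij}\times H_j$, for a $\Gamma$-invariant set $E_{ij}\subset Z$.

{\bf Claim 1.} If $i\ne i'$, then $E_{ij}\cap E_{i'j}$ is null.

{\it Proof of Claim 1.} Otherwise, Lemma \ref{commute}, applied to $H_{\hat i}$ and $H_i\subset H_{\widehat{i'}}$, gives a non-zero $\Gamma$-invariant $\xi\in L^2(Z\times H_j)$. We can view $|\xi|^2$ as an integrable $\Lambda$-invariant function on $Y\times W_j$. Integrating over $Y$ and taking the square root, we get a non-zero $\Lambda$-invariant vector in $L^2(\Omega/H_{\hat j})$. As $H_j$ is infinite, this contradicts Lemma \ref{finite}(2), with the roles of $\Gamma$ and $\Lambda$ exchanged. \hfill$\square$

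{\bf Claim 2.} For every $i$, the set $E=Z\setminus\bigcup_jE_{ij}$ is null.

{\it Proof of Claim 2.} Suppose not. For every $j$, the group $H_{\hat i}$ has no non-zero invariant vector in $L^2(E\times H_j)$. We construct maps $\eta^j_l:E\to\Prob(H_j)$, $l\geq1$, such that, as $l\to\infty$,
\begin{equation}\label{reiter}
\|\eta^j_l(gz)-b_j(g,z)\eta_l^j(z)\|_1\to0\ \text{ in measure, for all }g\in H_i.
\end{equation}

Let $H_j$ be biexact. The closed convex hull of the $H_{\hat i}$-orbit of $1_{E\times\{e\}}$ contains $0$. Hence there are $h_l\in H_{\hat i}$ such that $b_j(h_l,\cdot)\to\infty$ in measure on $E$. For $g\in H_i$ we have
$$b_j(h_l,gz)^{-1}=b_j(g,z)\,b_j(h_l,z)^{-1}\,b_j(g,h_lz)^{-1},$$
and the distribution of the last factor does not depend on $l$. So $\eta_l^j(z)=\alpha(b_j(h_l,z)^{-1})$ satisfies \eqref{reiter}, with $\alpha$ as in (F1).

Let $H_j\in\mathcal C_{\rm reg}$. Then ${\rm H}^2_{\rm b}(\Gamma,\ell^2(H_j))\ne0$ by (F2). For any non-null invariant set $E'\subset E$, (F3) applied to the coupling $E'\times\Gamma$ gives ${\rm H}^2_{\rm b}(\Gamma,L^2(E'\times H_j))\ne0$. By (F2), one of the groups $H_i$ and $H_{\hat i}$ fixes a non-zero vector of $L^2(E'\times H_j)$, and it must be $H_i$. Taking a function of largest support as before, we find an integrable $H_i$-invariant function which is positive on all of $E\times H_j$. Normalizing it on each fiber gives an $H_i$-equivariant map $E\to\Prob(H_j)$, which we take as $\eta^j_l$ for all $l$.

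By \eqref{reiter}, the product measures $\eta^1_l(z)\times\dots\times\eta^r_l(z)$ define almost $H_i$-invariant positive vectors of constant norm in $L^1(E\times\Gamma)$. Since $H_i$ acts on $E\times\Gamma$ freely and with a transversal, $H_i$ is amenable. This is a contradiction. \hfill$\square$

View the $E_{ij}$ as subsets of $Y\times Y$. By the two claims, for almost every $(y,y')$ there is a permutation $\sigma(y,y')$ of $\{1,\dots,r\}$ which sends $i$ to $j$ exactly when $(y,y')\in E_{ij}$.

The function $\int k_{ij}(w,w')k_{jl}(w',w'')\,dw'$ is a kernel from $W_i$ to $W_l$. By Fubini's theorem, it is positive at $(w,w'')$ for almost every triple at which the integrand is positive. Hence
$$\sigma(y,y'')=\sigma(y',y'')\,\sigma(y,y')$$
almost everywhere. Fix a generic $y''$. Then $\sigma(y,y')={\rm id}$ if and only if $y$ and $y'$ lie in the same level set of $\sigma(\cdot,y'')$. As $\sigma$ is $\Lambda$-invariant, $\Lambda$ permutes the non-null level sets, and it does so transitively. Let $Y'$ be one of them and $\Lambda'$ its stabilizer. Then $\Lambda\car Y$ is induced from $\Lambda'\car Y'$, and $k_{jj}$ restricts to a positive kernel $k_j$ on $\Omega'/H_{\hat j}$.

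Dividing $k_j$ by an invariant function, we may assume that $\sum_{h\in H_j}k_j(w,hw')=1$. Then $\prod_{j\notin J}k_j$ is a positive $\Lambda'$-invariant function on $\Omega'/H_J\times\Omega'/H_J$. Its integral in the second variable equals $m(Y')$, so it is a kernel. \hfill$\blacksquare$

{\it Proof of Theorem \ref{A}.} We use induction on $n$, the case $n=1$ being trivial. If some $\Gamma_i$ has property (T), we may assume that $i=1$. Regard the action as the product of $\Gamma_1\car X_1$ and $\Gamma_2\times\dots\times\Gamma_n\car X_2\times\dots\times X_n$.

We first show that the SOE splits with respect to these two factors. If $\Gamma_1$ has property (T), this follows from Lemma \ref{kazhdan} and Theorem \ref{T}. Otherwise all the $\Gamma_i$ belong to $\mathcal N$. Let $\Lambda'\car Y'$ be given by Lemma \ref{kernels}. The group $\Lambda'$ is finitely generated and icc, and $\Omega'$ is the coupling of an SOE with index $t/[\Lambda:\Lambda']$. This SOE splits by Theorem \ref{K}. So does the original one, by transitivity of induction.

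Thus $\Lambda\car Y$ is induced from a product action $\Lambda_1\times\Delta\car Y_1\times Y_\Delta$. Here $\Lambda_1\car Y_1$ is SOE to $\Gamma_1\car X_1$, and $\Delta\car Y_\Delta$ is SOE to the product of the other $n-1$ actions. The two indices have product $t/[\Lambda:\Lambda_1\times\Delta]$. The group $\Delta$ is a direct factor of a finite index subgroup of $\Lambda$, so it is finitely generated and icc. Applying the induction hypothesis to $\Delta\car Y_\Delta$ completes the proof. \hfill$\blacksquare$

{\it Proof of Corollary \ref{B}.} Suppose that the orbit equivalence relation is isomorphic to $\mathcal R_1\times\mathcal R_2$, with both factors having infinite classes. By \cite{FM75}, $\mathcal R_i$ is the orbit equivalence relation of an ergodic pmp action of a countable group. Lemma \ref{kazhdan} and Theorem \ref{T} show that $\Lambda\car Y$ is induced from a product of actions $\Lambda_i\car Y_i$ whose relations are stably isomorphic to the $\mathcal R_i$. In particular, the $\Lambda_i$ are infinite.

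Conversely, the relation of an action induced from a product action is the product of the relations of the two factors with the full relation on a finite set. \hfill$\blacksquare$

\section{Proof of Theorem \ref{C}}

Both examples come from one construction. Let $\Lambda=N\rtimes_\alpha\Gamma_1$, and let $\Gamma_1\car X_1$ and $N\car X_2$ be free ergodic pmp actions. Suppose that a map $\iota:X_1\to{\rm Aut}(N)$ and a cocycle $b:\Gamma_1\times X_1\to N$ satisfy
\begin{equation}\label{inner}
\alpha_g\circ\iota_x=\iota_{gx}\circ{\rm Ad}(b(g,x)).
\end{equation}
For $g\in\Gamma_1$ and $a\in N$, put
$$g(x,y)=(gx,b(g,x)y),\qquad a(x,y)=(x,\iota_x^{-1}(a)y).$$
By \eqref{inner}, these formulas define a pmp action of $\Lambda$ on $X_1\times X_2$. It is free and has the same orbits as the product action of $\Gamma_1\times N$.

{\it Proof of (1).} Let $(\Sigma_k)$ be a decreasing sequence of finite index normal subgroups of $\Gamma_1$ with trivial intersection. Put
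$$X_1=\varprojlim\Gamma_1/\Sigma_k,\qquad I=\bigsqcup_k\Gamma_1/\Sigma_k,\qquad N=\mathbb Z*\mathbb Z^{(I)}.$$
The compact group $X_1$ permutes $I$, which gives a homomorphism $\iota:X_1\to{\rm Aut}(N)$. Let $\alpha$ be its restriction to $\Gamma_1$, and let $\Gamma_1$ act on $X_1$ by translations. Then \eqref{inner} holds with $b=e$.

Let $\mathbb F_2\car X_2$ be a Bernoulli action. By \cite{OW80}, the orbits of the second generator are the orbits of a free action of $\mathbb Z^{(I)}$. Together with the first generator, this gives a free action of $N$ with the same orbits as $\mathbb F_2$.

We show that a finite index subgroup $N_0<N$ has trivial centralizer in $\Lambda$. We may assume that $N_0$ is normal in $N$. If $\lambda$ centralizes $N_0$, then so does $\lambda a\lambda^{-1}a^{-1}\in N$, for each $a\in N$. Since $N$ is icc, $\lambda$ centralizes $N$. As $\Gamma_1$ acts faithfully on the abelianization of $N$, we get $\lambda\in N$, and so $\lambda=e$. In particular, $\Lambda$ is icc.

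Suppose that $\Lambda_1\times\Lambda_2$ has finite index in $\Lambda$, with both factors non-trivial. Put $N_0=N\cap\Lambda_1\Lambda_2$. The groups $\Lambda_i\cap N\supset[\Lambda_i,N_0]$ are then non-trivial commuting normal subgroups of $N_0$. Centralizers of non-trivial elements of $N$ are abelian, so $N_0$ has a non-trivial abelian normal subgroup. This is impossible, since $N_0$ is a torsion-free non-trivial free product by the Kurosh theorem. \hfill$\blacksquare$

{\it Proof of (2).} Let $N$ be the group of finitely supported permutations of $\mathbb Z$, and let $T$ be the shift $j\mapsto j+1$. Fix a surjective homomorphism $\chi:\mathbb F_2\to\mathbb Z$, and put $\alpha_g={\rm Ad}(T^{\chi(g)})$. The group $\Lambda=N\rtimes_\alpha\mathbb F_2$ is generated by $\mathbb F_2$ and one transposition. By \cite{OW80}, any free ergodic pmp action $N\car X_2$ has the same orbits as a free action of $\mathbb Z$.

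Let $X_1$ be the product of the $2$-adic integers, on which $g\in\mathbb F_2$ acts by adding $\chi(g)$, with a Bernoulli shift of $\mathbb F_2$. This action is free and ergodic. For a $2$-adic integer $z\notin\mathbb Z$, let $J_k(z)\subset\mathbb Z$ be the interval with $2^k$ elements which contains $0$ and whose left endpoint is congruent to $z$ modulo $2^k$. These intervals increase to $\mathbb Z$, and $J_k(z+1)=J_k(z)+1$ for large $k$.

Let $e_z:\mathbb N\to\mathbb Z$ list the sets $J_0(z)$, $J_1(z)\setminus J_0(z),\dots$ in turn, each in increasing order. Then $e_{z+1}^{-1}Te_z$ has finite support. Fix a bijection $f:\mathbb Z\to\mathbb N$. For $x\in X_1$ with first coordinate $z$, put $\sigma_x=e_z\circ f$. Then
$$\iota_x={\rm Ad}(\sigma_x)\quad\text{and}\quad b(g,x)=\sigma_{gx}^{-1}T^{\chi(g)}\sigma_x\in N$$
satisfy \eqref{inner}.

The group $A<N$ of even permutations is infinite, simple and normal in $\Lambda$. It therefore lies in every finite index subgroup. Its centralizer in $\Lambda$ is $\ker\chi<\mathbb F_2$. As $\mathbb F_2$ is icc, it follows that $\Lambda$ is icc.

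Suppose that $\Lambda_1\times\Lambda_2$ has finite index in $\Lambda$, with both factors non-trivial. Then $A$ lies in one factor, say $\Lambda_1$, and so $\Lambda_2\subset\ker\chi$. The images of $\Lambda_1$ and $\Lambda_2$ in $\mathbb F_2$ are commuting normal subgroups of a finite index subgroup. The second is non-trivial, so the first is trivial. Thus $\Lambda_2$ has finite index in $\mathbb F_2$, which contradicts $\Lambda_2\subset\ker\chi$. \hfill$\blacksquare$

\end{document}
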